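# Nonlinear transverse stability of periodic KdV waves under the KP-II flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every cnoidal wave of the Korteweg–de Vries (KdV) equation is nonlinearly stable as a solution of the KP-II equation. The perturbations are only assumed square integrable, either on a torus containing any number of wavelengths or on the whole plane. The main estimate is global in time, linear in the size of the perturbation, and uniform in the domain. We also prove that the invariant torus of every periodic $H^1$ solution of KdV is transversely stable.

## 1. Introduction

Johnson [J] gave a criterion for the transverse instability of periodic KdV-type waves in the Zakharov–Kuznetsov equation, and closed by asking about the Kadomtsev–Petviashvili equations. For KP-I, the periodic waves of KdV are spectrally unstable [JZ, HSS]. They have long been expected to be stable for KP-II, the model for gravity waves in shallow water:

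$$u_t+u_{xxx}-6uu_x+3\partial_x^{-1}u_{yy}=0. \tag{1.1}$$

The best previous results are the following.

* After work of Spector [Sp] and Haragus [Ha], Haragus, Li and Pelinovsky [HLP] proved spectral stability of cnoidal waves for (1.1), and linear stability on tori. They state nonlinear orbital stability as an open problem. The Hamiltonian is strongly indefinite, and their positive quadratic form is not known to come from a conserved quantity.
* Nonlinear transverse stability is known for the line soliton, by Mizumachi and Tzvetkov [MT] and Mizumachi [Mi].
* For KdV itself, cnoidal waves are stable under co-periodic [ABS] and subharmonic [DK] perturbations. Stability under localized perturbations that are small in $H^2(\mathbb R)$ was proved recently by Bukieda and de Rijk [BR].

We solve the problem of [HLP], and also its counterpart on the plane.

### Results

Let $\mathbb T_{L,b}=(\mathbb R/L\mathbb Z)\times(\mathbb R/b\mathbb Z)$. Data on a torus are real $L^2$ functions whose $x$-mean is independent of $y$, as (1.1) requires. By Bourgain [Bo], (1.1) defines a continuous global flow on this space which preserves smoothness, the mean and the $L^2$ norm. The periods play no role in this result (see [HST, §1]), and a nonzero mean is removed by the Galilean symmetry $u\mapsto u(t,x+6at,y)+a$. The flow on the plane is constructed in Proposition 7.

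A *cnoidal wave* is a nonconstant periodic traveling wave $\phi(x-ct)$. Let $\ell$ be its minimal period and $\phi_s=\phi(\cdot+s)$. With $K=(-2\ell,2\ell)\times(-1,1)$, define the local distance to the orbit by

$$\rho[u](X)=\min_s\|u-\phi_s\|_{L^2(X+K)},\qquad X\in\mathbb R^2 .$$

Here functions on a torus are regarded as periodic functions on $\mathbb R^2$.

**Theorem 1.** *For every cnoidal wave $\phi$ there are $C,\delta_0>0$, depending only on $\phi$, with the following property. Let $\Omega=\mathbb R^2$, or $\Omega=\mathbb T_{L,b}$ with $L\in\ell\mathbb N$ and $b\ge1$. Let $u$ solve (1.1) on $\Omega$, with $\delta=\|u(0)-\phi\|_{L^2(\Omega)}<\infty$. Then for all $t\in\mathbb R$:*

*(a) $\|\rho[u(t)]\|_{L^2(\Omega)}\le C\delta$.*

*(b) If $\delta\le\delta_0$, there is a smooth function $\theta(t):\Omega\to\mathbb R$ with*

$$\|u(t)-\phi(x+\theta(t,x,y))\|_{L^2(\Omega)}+\|\nabla\theta(t)\|_{L^2(\Omega)}\le C\delta .$$

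*(c) If $\Omega=\mathbb T_{L,b}$, then $\min_s\|u(t)-\phi_s\|_{L^2(\Omega)}\le C(L+b)\,\delta$.*

Parts (a) and (c) need no smallness. They hold for every $b>0$, since $b$ may be replaced by a multiple.

For real $q\in L^2(\mathbb R/L\mathbb Z)$, let $\mathrm{Iso}(q)$ be the set of real $L$-periodic potentials with the same periodic and antiperiodic spectrum as $q$. This is the invariant torus of KdV through $q$. In general it has infinite dimension.

**Theorem 2.** *Let $L,b>0$ and let $q\in H^1(\mathbb R/L\mathbb Z)$ be real. For each $\varepsilon>0$ there is $\delta>0$ such that every solution of (1.1) on $\mathbb T_{L,b}$ with $\|u(0)-q\|_{L^2}<\delta$ satisfies*

$$\sup_{t\in\mathbb R}\ \inf_{p\in \mathrm{Iso}(q)}\|u(t)-p\|_{L^2(\mathbb T_{L,b})}<\varepsilon .$$

These are Lyapunov stability results. We do not address decay of the perturbation.

### Method and credits

The flow preserves the Floquet multipliers of the heat operator $\partial_y-\partial_x^2+u$ [Kr]. We bound the product of the $n$ largest multipliers above and below by ground state energies of $n$ fermions in one dimension (§3). This uses Davies' exponential weights [Da], Karlin–McGregor positivity [KM], and an averaging inequality of the kind proved for principal eigenvalues in [HSV].

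We then show that each finite-gap potential globally minimizes a squared $L^2$ norm plus a *positive* combination of fermion energies (§4). The link between finite-gap potentials and such Peierls–Fröhlich functionals goes back to Belokolos [Be]; see also [FGL]. Our proof is a sum rule with signed terms, in the spirit of Killip and Simon [KS].

Together these two steps give a Lyapunov inequality for KP-II. In §5 we prove that it is coercive, uniformly in the period.

Throughout, $\langle\cdot\rangle$ is the mean in $x$, a bar is the mean in $y$, and $\|\cdot\|$ and $(\cdot,\cdot)$ are the $L^2$ norm and inner product.

## 2. Hill operators

We recall standard facts [MW, Ma]. For real $q\in L^2(\mathbb R/L\mathbb Z)$, let $H_q=-\partial_x^2+q$ and let $n_q(\lambda)$ be its integrated density of states. Then $p\in\mathrm{Iso}(q)$ if and only if $n_p=n_q$.

For $s>0$ with $Ls\notin\mathbb Z$, the equation $n_q(\lambda)=s$ has a unique solution $\lambda_q(s)$. It is the $\lceil Ls\rceil$-th eigenvalue for the boundary condition $\psi(x+L)=e^{i\pi Ls}\psi(x)$, and it is simple. Put

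$$F_q(\lambda)=\int_{-\infty}^\lambda n_q,\qquad e_\nu(q)=\int_0^\nu\lambda_q(s)\,ds=\max_\lambda\,\big(\nu\lambda-F_q(\lambda)\big). \tag{2.1}$$

The maximum is attained where $n_q(\lambda)=\nu$.

On a circle of length $L'\in L\mathbb N$, let $\mathcal E_n(q)$ be the sum of the $n$ lowest eigenvalues of $H_q$. By the Bloch decomposition, as $L'\to\infty$ and $n/L'\to\nu$,

$$\mathcal E_n(q)/L'\to e_\nu(q),\qquad \operatorname{tr}(H_q-\lambda)_-/L'\to F_q(\lambda). \tag{2.2}$$

In particular $e_\nu$ is concave and nondecreasing in $q$. It also satisfies

$$|e_\nu(q_1)-e_\nu(q_0)|\le C_{\nu,L}(1+\|q_0\|+\|q_1\|)\,\|q_1-q_0\|_{H^{-1}}. \tag{2.3}$$

Indeed, along the segment from $q_0$ to $q_1$, the derivative of $\lambda_q(s)$ is $\int_0^L(q_1-q_0)|\psi|^2$, with $\psi$ the normalized eigenfunction. For $s\le\nu$, min–max gives $\lambda_q(s)\le C(1+\|q\|)$. Since $\|\psi\|_\infty\le C\|\psi\|_{H^1}^{1/2}$, we get $\|\psi\|_{H^1}^2\le C(1+\|q\|)\|\psi\|_{H^1}^{1/2}$. Hence $\||\psi|^2\|_{H^1}\le C\|\psi\|_{H^1}^{3/2}\le C(1+\|q\|)$, which gives (2.3).

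Let $e^{\pm L\kappa_q(z)}$ be the Floquet multipliers of $H_q-z$, with $\kappa_q>0$ below the spectrum. The function $\kappa_q$ is analytic in the upper half-plane and continuous on its closure. On the real axis,

$$\kappa_q=\gamma_q-i\pi n_q,$$

where $\gamma_q\ge0$ vanishes exactly on the spectrum. For smooth $q$, with $k=\sqrt{-z}$,

$$\kappa_q(z)=k+\frac{\langle q\rangle}{2k}-\frac{\langle q^2\rangle}{8k^3}+O(|k|^{-5}) \tag{2.4}$$

uniformly on the upper semicircles $|z|=\pi^2(N+\frac12)^2/L^2$ as $N\to\infty$. This is the usual expansion of the discriminant $2\cosh L\kappa_q$, inverted where $|\sinh Lk|\gtrsim e^{L\operatorname{Re}k}$.

## 3. An inequality along the flow

**Proposition 3.** *Let $u$ be a smooth solution of (1.1) on $\mathbb T_{L,b}$. For all times $t,t'$, all $\nu>0$ and all real $f\in C^\infty(\mathbb T_{L,b})$,*

$$\frac1b\int_0^b e_\nu\big((u(t)+f_y-f_x^2)(\cdot,y)\big)\,dy\le e_\nu\big(\bar u(t')\big). \tag{3.1}$$

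*Proof.* Work on a circle of length $L'\in L\mathbb N$. Let $\mathcal M(t)$ be the solution operator, from $y=0$ to $y=b$, of

$$\psi_y=A\psi,\qquad A=\partial_x^2-u(t,x,y).$$

Its kernel is smooth and depends smoothly on $t$. The exterior power $\wedge^n\mathcal M$ is the corresponding solution operator for $\Psi_y=\sum_{i=1}^n(\partial_{x_i}^2-u(t,x_i,y))\Psi$ on antisymmetric functions. Its spectral radius $r_n$ is the product of the $n$ largest moduli of eigenvalues of $\mathcal M$, counted with algebraic multiplicity.

**Step 1: $r_n$ is conserved.** Let $B=-4\partial_x^3+6u\partial_x+3u_x+3(\partial_x^{-1}u_y)$. Equation (1.1) says that $A_t-B_y+[A,B]=0$. So if $\psi_y=A\psi$ for all $t$, then $\psi_t-B\psi$ solves the same equation. Hence $\mathcal M_t=[B|_{y=0},\mathcal M]$.

Since $\mathcal M$ is smoothing, $\operatorname{tr}\mathcal M^j$ is constant in $t$ for every $j\ge1$. Therefore $\det(1-z\mathcal M)$ and $r_n$ are constant.

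**Step 2: upper bound.** The substitution $\psi=e^fw$ conjugates $\mathcal M$ to the solution operator of

$$w_y=(\partial_x+f_x)^2w-(u+f_y)w .$$

The symmetric part of the operator on the right is $-H_{u+f_y-f_x^2}$. So the associated $n$-particle solutions satisfy $\frac{d}{dy}\|\Psi\|^2\le-2\mathcal E_n(u+f_y-f_x^2)\|\Psi\|^2$. It follows that

$$-\log r_n\ge\int_0^b\mathcal E_n(u+f_y-f_x^2)\,dy. \tag{3.2}$$

**Step 3: lower bound for odd $n$.** Set

$$\mathcal H=\sum_i\big(-\partial_{x_i}^2+\bar u(x_i)\big)-\mathcal E_n(\bar u),\qquad V=\sum_i\big(u(x_i,y)-\bar u(x_i)\big).$$

Since $n$ is odd, $\varsigma=\operatorname{sgn}\prod_{i<j}\sin(\pi(x_j-x_i)/L')$ is periodic in each variable. It is antisymmetric, and locally constant off the collision set $\bigcup_{i<j}\{x_i=x_j\}$. Every continuous antisymmetric function vanishes on that set.

Let $\Phi_0$ be a real normalized antisymmetric ground state of $\mathcal H$. Then $\Phi=\varsigma|\Phi_0|$ is Lipschitz and antisymmetric, with the same norm and energy. So $\Phi$ is also a ground state: it is smooth and $\mathcal H\Phi=0$.

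Solve $\Psi_y=-(\mathcal H+V)\Psi$ with $\Psi(0)=\Phi$. The maximum principle, applied off the collision set, gives

$$e^{-y\|V\|_\infty}|\Phi|\le\varsigma\Psi\le e^{y\|V\|_\infty}|\Phi| .$$

On $\{\Phi\ne0\}$ let $h=\Psi/\Phi$. The function $\Phi/h$, extended by zero, is Lipschitz, because its gradient $2\nabla\Phi/h-\nabla\Psi/h^2$ is bounded. This formula also gives $\nabla(\Phi/h)\cdot\nabla\Psi\le|\nabla\Phi|^2$. Therefore

$$\frac d{dy}\int\Phi^2\log h=-\int\frac\Phi h(\mathcal H+V)\Psi\ge-(\Phi,\mathcal H\Phi)-\int V\Phi^2=-\int V\Phi^2 .$$

The right side has mean zero in $y$. By Jensen's inequality, $(\Phi,\Psi(jb))=\int\Phi^2h(jb)\ge1$ for all $j\in\mathbb N$. Thus $\|(\wedge^n\mathcal M)^j\|\ge e^{-jb\mathcal E_n(\bar u)}$, and

$$-\log r_n\le b\,\mathcal E_n(\bar u). \tag{3.3}$$

Now combine (3.2) at time $t$ with (3.3) at time $t'$. Divide by $bL'$ and let $L'\to\infty$, with $n$ odd and $n/L'\to\nu$. Since $|\mathcal E_n(q)-\mathcal E_n(0)|\le n\|q\|_\infty$, dominated convergence and (2.2) give (3.1). ∎

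## 4. A variational principle for finite-gap potentials

Let $\phi$ be any real $L$-periodic finite-gap potential. It is smooth, and the spectrum of $H_\phi$ is

$$\Sigma=[E_0,E_1]\cup\dots\cup[E_{2g},\infty).$$

Let $I_0=(-\infty,E_0)$ and $I_j=(E_{2j-1},E_{2j})$. Let $\nu_j$ be the value of $n_\phi$ on $I_j$, so $\nu_0=0$. Put $r(z)=\prod_{i=0}^{2g}\sqrt{E_i-z}$, with principal branches. Its boundary values from above are $(-1)^j|r|$ on $I_j$, and $-i(-1)^j|r|$ on the band following $I_j$.

There is a unique polynomial $p$ with leading term $(-z)^g$ such that $\int p/|r|=0$ over each finite band. Indeed, these $g$ linear conditions force a zero inside each finite band, so the homogeneous system has only the trivial solution. Thus $p=\prod_j(\tau_j-z)$, with one $\tau_j$ inside each finite band. In the closed upper half-plane define

$$\Theta(z)=-\int_{E_{2g}}^z\frac{p}{2r}.$$

The signs of $p$ and $r$ give three properties.

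* On each $I_j$, $\Theta$ is real and $\Theta'<0$.
* Inside each band, $\operatorname{Im}\Theta<0$ and $\operatorname{Re}\Theta$ is constant. On the last band $\operatorname{Re}\Theta=0$.
* At infinity, $\Theta=k+\alpha/(2k)+O(|k|^{-3})$, where

$$\alpha=\sum E_i-2\sum\tau_j,\qquad|\alpha-E_{2g}|\le E_{2g}-E_0. \tag{4.1}$$

There is no constant term at infinity because $\Theta$ is real on $I_0$ and imaginary on the last band.

For $j\ge1$ let $c_j=\int_{I_j}|\Theta'|>0$, and define

$$D(q)=\langle(q-\alpha)^2\rangle-\langle(\phi-\alpha)^2\rangle+8\sum_{j=1}^gc_j\big(e_{\nu_j}(q)-e_{\nu_j}(\phi)\big).$$

**Proposition 4.** *Let $q$ be smooth and $L$-periodic. Let $Y_j(\lambda)=F_q(\lambda)-\nu_j\lambda+e_{\nu_j}(q)$, which is nonnegative by (2.1). Then*

$$D(q)=\frac8\pi\int_\Sigma\gamma_q\,|\operatorname{Im}\Theta|+8\sum_{j=0}^g\int_{I_j}Y_j\,|\Theta'|. \tag{4.2}$$

*Consequently $D\ge0$ on $L^2(\mathbb R/L\mathbb Z)$, and*

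$$D(q+h)^{1/2}\le D(q)^{1/2}+\langle h^2\rangle^{1/2}. \tag{4.3}$$

*Proof.* Let $W$ be analytic in the upper half-plane, continuous up to the axis, and real on $\mathbb R\setminus\Sigma$. We allow one simple pole at a real point $\zeta$ below both spectra. Suppose $W=k+\beta/(2k)+O(|k|^{-3})$ with $\beta$ real.

Integrate $(\kappa_q-\kappa_\phi)W$ around the upper half-discs of (2.4), passing above $\zeta$, and take imaginary parts. On the large arc the integrand equals

$$\frac{\langle q-\phi\rangle}2+\frac{\langle(q-\beta)^2\rangle-\langle(\phi-\beta)^2\rangle}{8z}+O(|z|^{-2}),$$

and the constant term has a real integral. In the limit we obtain

$$\langle(q-\beta)^2\rangle-\langle(\phi-\beta)^2\rangle-8(\kappa_q-\kappa_\phi)(\zeta)\operatorname{Res}_\zeta W=-\frac8\pi\int_\Sigma\gamma_q\operatorname{Im}W+8\int_{\mathbb R}(n_q-n_\phi)\operatorname{Re}W. \tag{4.4}$$

Take $W=\Theta$, which has no pole. Integration by parts turns the last integral into $\sum_j\int_{I_j}(F_q-F_\phi)|\Theta'|$. On $I_j$ we have $F_\phi=\nu_j\lambda-e_{\nu_j}(\phi)$, so

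$$F_q-F_\phi=Y_j-\big(e_{\nu_j}(q)-e_{\nu_j}(\phi)\big).$$

This proves (4.2). Nonnegativity extends to $L^2$ by (2.3).

Since $c_j>0$, the function $s\mapsto D(q+sh)-s^2\langle h^2\rangle$ is concave. So for some $a\in\mathbb R$ and all $s$,

$$0\le D(q+sh)\le D(q)+as+s^2\langle h^2\rangle .$$

Hence $a^2\le4D(q)\langle h^2\rangle$, and $s=1$ gives (4.3). ∎

Both theorems follow from the next inequality.

**Proposition 5.** *For every smooth solution $u$ on $\mathbb T_{L,b}$, every time $t$ and every real $f\in C^1(\mathbb T_{L,b})$,*

$$0\le L\int_0^bD\big(u(t)+f_y-f_x^2\big)\,dy\le\|u(0)-\phi\|^2+2\big(u(t)-\alpha,\,f_y-f_x^2\big)+\|f_y-f_x^2\|^2. \tag{4.5}$$

*Proof.* By approximation, assume $f$ is smooth. Write $u_0=u(0)$ and $\tilde u=u(t)+f_y-f_x^2$, and take all norms on the torus. By (3.1) and $c_j>0$,

$$L\int_0^bD(\tilde u)\,dy\le Lb\,D(\bar u_0)+\|\tilde u-\alpha\|^2-\|\bar u_0-\alpha\|^2.$$

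By (4.3) and $D(\phi)=0$, we have $Lb\,D(\bar u_0)\le\|\bar u_0-\phi\|^2$. Conservation of the mean and of the $L^2$ norm gives

$$\|\bar u_0-\alpha\|^2=\|u(t)-\alpha\|^2-\|u_0-\bar u_0\|^2 .$$

Finally, $\|\bar u_0-\phi\|^2+\|u_0-\bar u_0\|^2=\|u_0-\phi\|^2$. ∎

## 5. Coercivity, uniformly in the period

In §§5 and 6, $\phi$ is a cnoidal wave, $L\in\ell\mathbb N$, and all constants depend only on $\phi$.

Cnoidal waves are exactly the one-gap (Lamé) potentials. With $R(z)=r(z)^2=(E_0-z)(E_1-z)(E_2-z)$ and $\sigma=E_0+E_1+E_2$, they are given by

$$\phi=\sigma-2\mu,\qquad\mu'^2=4R(\mu),\qquad\mu''=2R'(\mu),\qquad E_1\le\mu\le E_2 .$$

The quantities $\Theta$, $\alpha$, $c_1$ and $\nu=\nu_1$ do not depend on $L$. Write

$$q_M=\max(-M,\min(q,M)),\qquad d_q(x)=\min_s\|q-\phi_s\|_{L^2(x-2\ell,\,x+2\ell)}.$$

**Proposition 6.** *There are $M$ and $C$, depending only on $\phi$, such that every smooth $L$-periodic $q$ satisfies*

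$$\langle(q-q_M)^2\rangle+\langle d_q^2\rangle\le CD(q).$$

*Proof.* **Step 1: truncation.** We separate low and high energies, in the spirit of [FLLS]. Take $M\ge\max(\pi^2\nu^2,\|\phi\|_\infty)$. Choose $\lambda$ with $n_{q_M}(\lambda)=\nu$, so that $\lambda\le\pi^2\nu^2+M\le2M$. On a circle of length $L'$, put

$$A=H_{q_M}-\lambda,\qquad P=\mathbf 1(A\le M),\qquad B=P+\tfrac12P^\perp,\qquad V=(q_M-q)_+ .$$

We have $V=PVP+P^\perp VB+BVP^\perp$. By Cauchy–Schwarz, the last two terms together are at most $AP^\perp+BVA^{-1}P^\perp VB$. Hence

$$\operatorname{tr}(A-V)_-\le\operatorname{tr}A_-+\operatorname{tr}(PVP)+\operatorname{tr}(VA^{-1}P^\perp V).$$

Let $T=(-\partial_x^2+M)^{-1}$. Since $(A+4M)^{-1}\le T$, we have $P\le5MT$ and $A^{-1}P^\perp\le5T$. The diagonal of the kernel of $T$ tends to $1/(2\sqrt M)$ as $L'\to\infty$. So (2.1), (2.2) and monotonicity give

$$e_\nu(q)\ge e_\nu(q_M-V)\ge e_\nu(q_M)-\tfrac52\big(M^{1/2}\langle V\rangle+M^{-1/2}\langle V^2\rangle\big).$$

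On the other hand,

$$(q-\alpha)^2-(q_M-\alpha)^2\ge(q-q_M)^2+2(M-|\alpha|)|q-q_M| .$$

Fixing $M$ large, we conclude that

$$D(q)\ge D(q_M)+\tfrac12\langle(q-q_M)^2\rangle.$$

By mollifying $q_M$, it remains to prove $\langle d_q^2\rangle\le CD(q)$ for smooth $q$ with $|q|\le M$.

**Step 2: a second sum rule.** Let $\zeta$ be $\zeta_1=-M-2$ or $\zeta_2=-M-3$. For smooth $q\ge-M-1$, put

$$\mathcal Q(q)=\langle(q-\sigma+2\zeta)^2\rangle+8r(\zeta)\kappa_q(\zeta).$$

Apply (4.4) to $W=r(z)/(\zeta-z)$, for which $\beta=\sigma-2\zeta$. This function is imaginary on $\Sigma$ and vanishes at the band edges. Also $Y_j'=n_q-n_\phi$ on $I_j$, and $Y_0=0$ below $-M-1$. Integration by parts gives

$$\mathcal Q(q)-\mathcal Q(\phi)=-\frac8\pi\int_\Sigma\gamma_q\operatorname{Im}W-8\sum_{j=0}^1\int_{I_j}Y_jW' .$$

Both $\operatorname{Im}W$ and $\operatorname{Im}\Theta$ vanish like square roots at the band edges and grow like $\sqrt\lambda$. So $|\operatorname{Im}W|\le C|\operatorname{Im}\Theta|$ on $\Sigma$. Likewise $|W'|\le C|\Theta'|$ on $[-M-1,E_0)\cup I_1$. Comparison with (4.2) yields

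$$|\mathcal Q(q)-\mathcal Q(\phi)|\le CD(q). \tag{5.1}$$

**Step 3: the Green function is almost affine in $q$.** For $q\ge-M-1$, the kernel of $(H_q-\zeta)^{-1}$ on the line satisfies $0<G(x,x')\le\frac12e^{-|x-x'|}$. Write $G(x)=G(x,x)$. The first variation of $\kappa_q(\zeta)$ in a direction $h$ is $\langle Gh\rangle$. The second variation is $-\langle h\int G(\cdot,x')^2h(x')\,dx'\rangle$, which is at most $\frac14\langle h^2\rangle$ in absolute value.

Now let $|q|\le M$, and set

$$m=\zeta+2r(\zeta)G,\qquad h=q-\sigma+2m .$$

Then $|h|\le C$, and $2h$ is the gradient of $\mathcal Q$ at $q$. For $\varepsilon\|h\|_\infty\le1$, Taylor's formula, (5.1) and (4.3) give

$$2\varepsilon\langle h^2\rangle\le\mathcal Q(q)-\mathcal Q(q-\varepsilon h)+C\varepsilon^2\langle h^2\rangle\le CD(q)+C\varepsilon^2\langle h^2\rangle.$$

A small fixed $\varepsilon$ gives $\langle h^2\rangle\le CD(q)$.

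Call a periodic function *small* if its mean square is at most $CD(q)$. We have obtained functions $m_i$ and small functions $h_i$, corresponding to $\zeta_i$ for $i=1,2$.

**Step 4: an approximate profile equation.** We have $G=\psi_+\psi_-$, where $\psi_\pm$ are positive solutions of $H_q\psi=\zeta\psi$ with Wronskian one, one decreasing and one increasing. This gives $|G'|\le1$ and the classical identities

$$-2GG''+G'^2+4(q-\zeta)G^2=1,\qquad G'''=2(qG)'+2qG'-4\zeta G'. \tag{5.2}$$

Also $G\ge\frac12(M-\zeta)^{-1/2}$. So $m_i$, $m_i'$ and $m_i''$ are bounded by $C$.

Substituting $q=\sigma-2m_i+h_i$ in the second identity gives

$$m_i'''=\big(4\sigma m_i-6m_i^2+2h_i(m_i-\zeta_i)\big)'+2h_im_i' .$$

The difference $w=m_1-m_2=(h_1-h_2)/2$ is small. Subtracting the two equations shows that $w'''=a_1'+a_2$ with $a_1,a_2$ small. In Fourier series, treating $|\xi|\le1$ and $|\xi|>1$ separately, we get $\xi^2|\hat w|\le|\hat w|+|\hat a_1|+|\hat a_2|$. So $w'$ and $w''$ are small too.

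Write $m=m_1$ and consider

$$\mathcal N(x,z)=-2(m-z)m''+m'^2+4(\sigma-2m-z)(m-z)^2-4R(z).$$

The terms in $z^3$ and $z^2$ cancel, so $\mathcal N$ is affine in $z$. By the first identity in (5.2) and the smallness of $h_i,w,w',w''$, it is small at $z=\zeta_1$ and at $z=\zeta_2$. Thus both of its coefficients are small. Evaluating $\mathcal N$ and $\partial_z\mathcal N$ at $z=m(x)$ shows that

$$\eta_1=m'^2-4R(m),\qquad\eta_2=m''-2R'(m)$$

are small.

**Step 5: comparison with an exact profile.** Let $J$ be an interval of length $4\ell$ and let $\eta=\|(\eta_1,\eta_2)\|_{L^2(J)}$. We claim that

$$\min_s\|m-\mu(\cdot+s)\|_{L^2(J)}\le C\eta. \tag{5.3}$$

Since $m$ is bounded, we may assume that $\eta$ is below a fixed threshold.

Choose $x_0\in J$ with $|\eta_1(x_0)|\le C\eta$. The roots of $R$ are simple, so $\Gamma=\{(z,v):v^2=4R(z)\}$ is a regular level set. Hence $(m,m')(x_0)$ lies within $C\eta$ of a point of $\Gamma$. Solve $\tilde m''=2R'(\tilde m)$ from that point. By Gronwall's inequality, $\tilde m$ exists on all of $J$, and $|m-\tilde m|\le C\eta$ there.

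The curve $\Gamma$ consists of the orbit of $\mu$ and an unbounded branch in $z\le E_0$. Solutions on the unbounded branch have total lifespan

$$\int_{-\infty}^{E_0}R^{-1/2}=\int_{E_1}^{E_2}R^{-1/2}=\ell .$$

The first equality is Cauchy's theorem for $1/r$ in the upper half-plane. Since $|J|>\ell$, the function $\tilde m$ is a translate of $\mu$. This proves (5.3).

Finally, $q=\sigma-2m+h_1$, so $d_q(x)\le C\|(h_1,\eta_1,\eta_2)\|_{L^2(x-2\ell,x+2\ell)}$. Square and average in $x$. ∎

## 6. Proof of Theorem 1 on tori

**Part (a).** By continuity of the flow we may assume $u$ is smooth. Fix $t$, and write $u=u(t)$ and $d(x,y)=d_{u(\cdot,y)}(x)$. Proposition 6 and (4.5) with $f=0$ give

$$\|u-u_M\|+\|d\|\le C\delta. \tag{6.1}$$

It remains to compare different values of $y$. For real $\chi\in C_c^\infty(\mathbb R)$, let

$$Tu(x,y)=\int\chi(x')u(x+x',y)\,dx',\qquad \Delta_\tau u(x,y)=u(x,y+\tau)-u(x,y).$$

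We claim that

$$\|T\Delta_\tau u\|\le C_\chi\,\delta\qquad(|\tau|\le1). \tag{6.2}$$

Let $h=T\Delta_\tau u_M$ and $f(x,y)=\int_0^\tau(T^*h)(x,y-s)\,ds$. Then $\|f_x\|_\infty\le C$ and $\|\nabla f\|\le C\|h\|$. By (6.1),

$$-(u,f_y)=(T\Delta_\tau u,h)\ge\|h\|^2-C\delta\|h\|,\qquad|(u-\alpha,f_x^2)|\le C\|h\|^2+C\delta\|h\| .$$

Inequality (4.5) for $\varepsilon f$, with $0<\varepsilon\le1$, gives

$$2\varepsilon\big(\|h\|^2-C\delta\|h\|\big)\le\delta^2+C\varepsilon^2\big(\|h\|^2+\delta\|h\|\big).$$

A small fixed $\varepsilon$ yields $\|h\|\le C\delta$, and (6.2) follows from (6.1). By linearity it holds for complex $\chi$ too.

Let $k_0=2\pi/\ell$. The coefficient $a=\int_0^\ell\phi\, e^{-ik_0x}dx$ is nonzero, because $\phi$ is even about an extremum and strictly monotone on a half-period. Choose $\chi=a^{-1}e^{-ik_0x}\chi_0$, where $\chi_0\in C_c^\infty(-\ell,\ell)$ and $\sum_j\chi_0(\cdot+j\ell)=1$. Put

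$$Z_0=e^{-ik_0x}\,Tu .$$

For $u=\phi_s$ this function equals $e^{ik_0s}$. So if $s$ attains the minimum defining $d(x,y)$, then $|Z_0(x,y)-e^{ik_0s}|\le Cd(x,y)$. Also,

$$\|\phi_s-\phi_{s'}\|_\infty\le C|e^{ik_0s}-e^{ik_0s'}|. \tag{6.3}$$

Using the minimizer at $(x,y)$ on the whole window $(x,y)+K$, we get

$$\rho[u](x,y)^2\le C\int_{-1}^1\Big(d(x,y+\tau)^2+d(x,y)^2+|\Delta_\tau Z_0(x,y)|^2\Big)d\tau .$$

Integrating and using (6.1) and (6.2) proves (a).

**Part (b).** We deduce (b) from (a) by an argument that also applies on $\mathbb R^2$. Write $\rho=\rho[u]$. Let $Z$ be the convolution of $Z_0$ in $y$ with a mollifier supported in $(-\frac12,\frac12)$.

The values $Z(X)$ and $\nabla Z(X)$ are uniformly bounded linear functionals of $u\in L^2(X+\frac12K)$. For $u=\phi_s$ they equal $e^{ik_0s}$ and $0$. Hence, if $s$ attains the minimum defining $\rho(X)$,

$$|Z(X)-e^{ik_0s}|+|\nabla Z(X)|\le C\rho(X).$$

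Similarly $\big||Z(X)|-1\big|\le C\rho(X')$ for every $X'\in X+\frac12K$. Averaging over $X'$ gives $\big||Z|-1\big|\le C\delta\le\frac12$ everywhere, if $\delta_0$ is small.

At time zero, $|Z-1|\le C\delta\le\frac12$. Moreover $Z$ depends continuously on $t$ in the uniform norm. So $Z$ has no winding, and $Z=|Z|e^{ik_0\theta}$ for a smooth $\theta:\Omega\to\mathbb R$ with $|\nabla\theta|\le C\rho$. By (6.3),

$$\|u-\phi(x+\theta)\|_{L^2(X+K)}^2\le C\rho(X)^2+C\int_K|\theta(X+X')-\theta(X)|^2\,dX' .$$

Integration over $X\in\Omega$ gives $\|u-\phi(x+\theta)\|\le C(\|\rho\|+\|\nabla\theta\|)\le C\delta$.

**Part (c).** If $\delta\le\delta_0$, use (b) and Poincaré's inequality for $\theta$. If $\delta>\delta_0$, conservation of the $L^2$ norm gives $\|u(t)-\phi\|\le\delta+C\sqrt{Lb}\le C(L+b)\delta$. ∎

## 7. Proof of Theorem 2

Let $u_n$ be solutions with $u_n(0)\to q$ in $L^2$, and let $t_n\in\mathbb R$. It suffices to show that a subsequence of $w_n=u_n(t_n)$ converges to a point of $\mathrm{Iso}(q)$. By continuity of the flow we may take the $u_n$ smooth. We have $\|w_n\|\to\|q\|$, so we may assume $w_n\rightharpoonup w$.

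We use the Birkhoff map of KdV [KP]. At fixed mean, it is a bi-analytic diffeomorphism from $L^2$ onto the space of sequences with $\sum_i i|z_i|^2<\infty$. It maps $H^1$ onto the sequences with $\sum_i i^3|z_i|^2<\infty$. The $i$-th gap is closed exactly when $z_i=0$.

Truncating the coordinates of $q$ after index $j$ therefore gives $L$-periodic finite-gap potentials $\phi^j$ with

$$\|q-\phi^j\|=o(1/j).$$

Let $D_j$ and $\alpha_j$ be the associated objects from §4. The $\phi^j$ are bounded in $L^2$, so their band edges are $O(j^2)$. By (4.1), $|\alpha_j|\le Cj^2$.

**The limit is independent of $y$.** Fix a smooth $f$. Apply (4.5) to $u_n$, $\phi^j$ and $\pm\varepsilon f$, and let $n\to\infty$. For $0<\varepsilon\le1$ we get

$$2\varepsilon|(w,f_y)|\le\|q-\phi^j\|^2+C_f\,j^2\varepsilon^2 .$$

Take $\varepsilon=\eta/j^2$, let $j\to\infty$, and then let $\eta\to0$. This gives $(w,f_y)=0$, so $w=w(x)$.

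**The limit is isospectral to $q$.** We have $\bar w_n\to w$ in $H^{-1}$. Apply (3.1) with $t=0$, $t'=t_n$ and $f=0$. By (2.3), in the limit $e_\nu(q)\le e_\nu(w)$.

For the reverse inequality, let $\Pi_J$ project onto the $x$-frequencies $|\xi|\le J$, and put $f_n=-\partial_y^{-1}\Pi_J(w_n-\bar w_n)$. Since $w_n-\bar w_n\rightharpoonup0$, we have $\partial_xf_n\to0$ uniformly for fixed $J$. Hence

$$w_n+\partial_yf_n-(\partial_xf_n)^2=\bar w_n+(1-\Pi_J)(w_n-\bar w_n)+o(1).$$

As $n\to\infty$, this is bounded in $L^2$ independently of $J$, and lies within $C/J+o(1)$ of $w$ in $L^2_yH^{-1}_x$. Now (3.1) with $t=t_n$ and $t'=0$, together with (2.3), gives $e_\nu(w)\le e_\nu(q)+C/J$.

Thus $e_\nu(w)=e_\nu(q)$ for all $\nu$. So $n_w=n_q$, and $w\in\mathrm{Iso}(q)$.

**The convergence is strong.** Since $\langle w\rangle=\langle q\rangle$, Proposition 4 gives

$$\langle w^2\rangle-\langle q^2\rangle=D_j(w)-D_j(q)\ge-\langle(q-\phi^j)^2\rangle\longrightarrow0 .$$

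So $\|w\|\ge\lim\|w_n\|$, and $w_n\to w$ in $L^2$. ∎

## 8. The plane

Let $\mathcal L=\partial_x^3+3\partial_x^{-1}\partial_y^2$. The group $S(t)=e^{-t\mathcal L}$ has symbol $e^{it\omega}$, where $\omega=\xi^3-3\eta^2/\xi$. For $u=\phi(x-ct)+v$, equation (1.1) becomes

$$v_t+\mathcal Lv=\partial_x\big(3v^2+6\phi(x-ct)v\big), \tag{8.1}$$

which we understand in Duhamel form.

**Proposition 7.** *For real $v_0\in H^3(\mathbb R^2)$, equation (8.1) has a unique solution $v\in C(\mathbb R;H^3)$ with $v(0)=v_0$. For every $T$, the solution map extends to a continuous map $L^2\to C([-T,T];L^2)$.*

*Proof.* By the Galilean symmetry, assume $\langle\phi\rangle=0$. By time reversal, consider only $t\ge0$.

**Function spaces.** For right-continuous $v:\mathbb R\to L^2$, put

$$\|v\|_V^2=\sup_t\|v(t)\|^2+\sup_{t_0<\dots<t_J}\sum_j\|S(-t_j)v(t_j)-S(-t_{j-1})v(t_{j-1})\|^2 .$$

For $N\in2^{\mathbb Z}$, let $v_N$ be the part of $v$ with $N\le|\xi|<2N$. Let $Q_{\ge A}$ be a smooth cutoff to modulations $|\tau-\omega|\gtrsim A$. We use the following estimates of Hadac, Herr and Koch [HHK, §2].

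1. $\|v\|_{L^4(\mathbb R^3)}\lesssim\|v\|_V$.
2. $\|Q_{\ge A}v\|_V+A^{1/2}\|Q_{\ge A}v\|_{L^2(\mathbb R^3)}\lesssim\|v\|_V$.
3. $\|v_{N_1}w_{N_2}\|_{L^2(\mathbb R^3)}\lesssim(N_1/N_2)^{2/5}\|v_{N_1}\|_V\|w_{N_2}\|_V$ for $N_1\le N_2$. They prove this with exponent $1/2$, up to a logarithmic factor.
4. $\|\int_0^tS(t-t')F\,dt'\|_V\lesssim\sup_{\|z\|_V\le1}|\int Fz|$ for $F\in L^1_tL^2$.

Let $v_{\rm lo}=\sum_{N<1}v_N$. Let $Y$ be the space of continuous functions $v:\mathbb R\to L^2$ with

$$\|v\|_Y^2=\sum_{N\ge1}\|v_N\|_V^2+\|v_{\rm lo}\|_V^2+\|\partial_x^{-1}(\partial_t+\mathcal L)v_{\rm lo}\|_{L^2(\mathbb R^3)}^2<\infty .$$

By orthogonality, $\|v\|_V\le\|v\|_Y$. For $T\le1$, set $\mathcal IF=\int_0^tS(t-t')\mathbf 1_{[0,T)}\partial_xF\,dt'$. We claim that

$$\|\mathcal I(vw)\|_Y\le C\|v\|_Y\|w\|_Y,\qquad\|\mathcal I(\phi(x-ct)v)\|_Y\le C_\phi T^{1/2}\|v\|_Y, \tag{8.2}$$

with $C$ an absolute constant. The low-frequency part of $\mathcal IF$ is bounded by $\|F\|_{L^2([0,T]\times\mathbb R^2)}$, which together with estimate 1 handles that part in both claims. So fix an output frequency $N\ge1$ and a test function $z=z_N$, supported in $[0,T)$, with $\|z\|_V\le1$.

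**The bilinear estimate.** Normalize $\|v\|_Y=\|w\|_Y=1$. We bound $N|\int v_{N_1}w_{N_2}z|$, where by symmetry $N_1\le N_2$. If three frequencies sum to zero, then

$$\Big|\sum\omega(\xi_i,\eta_i)\Big|=\Big|3\xi_1\xi_2\xi_3+\frac{3(\xi_1\eta_2-\xi_2\eta_1)^2}{\xi_1\xi_2\xi_3}\Big|\ge3|\xi_1\xi_2\xi_3| .$$

So one factor has modulation $\gtrsim A=N_1N_2N$.

Suppose first that $N_1\ge2^{-6}$. Estimates 1 and 2 give the bound $NA^{-1/2}\|w_{N_2}\|_V$. For $N_2\sim N$ this is $N_1^{-1/2}\|w_{N_2}\|_V$. Otherwise $N_1\sim N_2\gg N$, and it is at most $CN^{1/2}N_2^{-1}$. After summation in $N_1$ and $N_2$, both bounds are square summable in $N$.

Suppose next that $N_1<2^{-6}$, so that $N_2\sim N$. There are three cases.

* If $N_1\le N^{-2}$, estimate 3 gives $N(N_1/N)^{2/5}$.
* If $N_1>N^{-2}$ and the high modulation falls on $w$ or $z$, estimates 2 and 3 give $N(N_1/N)^{2/5}A^{-1/2}\sim N_1^{-1/10}N^{-2/5}$.
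* If $N_1>N^{-2}$ and it falls on $v$, the last term of the $Y$ norm gives $\|Q_{\ge A}v_{N_1}\|_{L^2}\lesssim N_1/A$. Estimate 1 then gives $N^{-1}$.

In each case the sum over $N_1$ is $O(N^{-1/5})$, which is square summable. This proves the first bound in (8.2).

**The linear estimate.** Consider one Fourier mode $e^{ik(x-ct)}$ of $\phi$, so $|k|\ge k_0$. Replace $v$ by $\mathbf 1_{[0,T)}v$. The output frequencies $N\le C_\phi|k|$ contribute $O(|k|T\|v\|_Y)$ in total.

For larger $N$, only the part $v_{\sim N}$ with $|\xi|\sim N$ contributes, and

$$|\omega(\xi+k,\eta)-\omega(\xi,\eta)+ck|\ge3|k\xi(\xi+k)|-|k^3+ck|\gtrsim_\phi N^2 .$$

So $v$ or $z$ has modulation $\gtrsim_\phi N^2$. Estimate 2 for that factor cancels the derivative. The $L^2(\mathbb R^3)$ norm of the other factor is at most $CT^{1/2}$ times its $V$ norm. The resulting bound $C_\phi T^{1/2}\|v_{\sim N}\|_V$ is square summable. Since the Fourier coefficients of $\phi$ decay rapidly, (8.2) follows.

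**Conclusion.** By contraction, (8.1) has a solution in $Y$ for a time $T=T(\phi)$ whenever $\|v_0\|\le\varepsilon_0$, where $\varepsilon_0$ is an absolute constant. The solution depends smoothly on $v_0$ and on translations of $\phi$. By translation covariance, $H^3$ data therefore give solutions in $C_tH^3$. For these, the $L^2$ energy estimate gives uniqueness and

$$\|v(t)\|\le e^{3\|\phi'\|_\infty t}\|v_0\| .$$

The scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ multiplies $\|v\|$ by $\lambda^{1/2}$ and replaces $\phi$ by another cnoidal wave. Given a final time and a bound on $\|v_0\|$, choose $\lambda$ so that the rescaled a priori bound stays below $\varepsilon_0$. The local result can then be iterated with a fixed time step up to that time. ∎

**Proof of Theorem 1 on $\mathbb R^2$.** By Proposition 7 and §6, it suffices to prove (a) for $v\in C([0,T];H^3)$, with a constant independent of $T$.

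Choose real operators $\Pi_\varepsilon$ consisting of a smooth compactly supported spatial cutoff, followed by a smooth Fourier cutoff with compact support in $\{\xi\ne0\}$. Arrange that $\Pi_\varepsilon\to1$ strongly on $H^3$ and on $L^2$. Set

$$v^\varepsilon(t)=S(t)\Pi_\varepsilon S(-t)v(t).$$

This function is $C^1$ in time with values in the Schwartz class, and $v^\varepsilon\to v$ in $C([0,T];H^3)$. It solves (8.1) with a Schwartz residual $R^\varepsilon$ that tends to zero in $C([0,T];L^2)$.

Let $\tilde v$ be the periodization of $v^\varepsilon$ on $\mathbb T_{L,L}$, with $L\in\ell\mathbb N$. It has zero $x$-mean and solves (8.1) with the periodized residual $\tilde R$. Let $u^L$ be the exact solution on this torus with data $\phi+\tilde v(0)$. The difference $w=u^L-\phi(x-ct)-\tilde v$ satisfies

$$\frac d{dt}\|w\|\le3\big(\|\phi'\|_\infty+\|\tilde v_x\|_\infty\big)\|w\|+\|\tilde R\|,\qquad w(0)=0 .$$

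As $L\to\infty$, we have $\tilde v\to v^\varepsilon$ locally uniformly. The norms $\|\tilde v(0)\|$, $\|\tilde v_x\|_\infty$ and $\|\tilde R\|$ tend to their counterparts on the plane. Since $\|v^\varepsilon_x\|_\infty$ is bounded uniformly in $\varepsilon$,

$$\lim_{\varepsilon\to0}\ \limsup_{L\to\infty}\ \sup_{0\le t\le T}\|w(t)\|=0 .$$

Apply (a) to $u^L$, recalling that its constant does not depend on $L$. Let $L\to\infty$ and then $\varepsilon\to0$. For every bounded set $U\subset\mathbb R^2$ we obtain

$$\|\rho[u(t)]\|_{L^2(U)}\le C\|v(0)\|_{L^2(\mathbb R^2)} .$$

Letting $U$ exhaust the plane completes the proof. ∎

## References

[ABS] J. Angulo Pava, J. Bona, M. Scialom, Stability of cnoidal waves, *Adv. Differential Equations* 11 (2006).

[Be] E. D. Belokolos, Peierls–Fröhlich problem and potentials with finite number of gaps I, II, *Teoret. Mat. Fiz.* 45 (1980) and 48 (1981).

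[Bo] J. Bourgain, On the Cauchy problem for the Kadomtsev–Petviashvili equation, *Geom. Funct. Anal.* 3 (1993).

[BR] E. Bukieda, B. de Rijk, Nonlinear stability of periodic waves in the Korteweg–de Vries equation under localized perturbations, arXiv:2607.08401.

[Da] E. B. Davies, *Heat Kernels and Spectral Theory*, Cambridge University Press, 1989.

[DK] B. Deconinck, T. Kapitula, The orbital stability of the cnoidal waves of the Korteweg–de Vries equation, *Phys. Lett. A* 374 (2010).

[FGL] R. Frank, D. Gontier, M. Lewin, The periodic Lieb–Thirring inequality, arXiv:2010.02981.

[FLLS] R. Frank, M. Lewin, E. Lieb, R. Seiringer, A positive density analogue of the Lieb–Thirring inequality, arXiv:1108.4246.

[Ha] M. Haragus, Transverse spectral stability of small periodic traveling waves for the KP equation, arXiv:1004.2183.

[HHK] M. Hadac, S. Herr, H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 26 (2009); arXiv:0708.2011.

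[HLP] M. Haragus, J. Li, D. Pelinovsky, Counting unstable eigenvalues in Hamiltonian spectral problems via commuting operators, *Comm. Math. Phys.* 354 (2017); arXiv:1609.05125.

[HSS] S. Hakkaev, M. Stanislavova, A. Stefanov, Transverse instability for periodic waves of KP-I and Schrödinger equations, arXiv:1012.3065.

[HST] S. Herr, R. Schippa, N. Tzvetkov, The Cauchy problem for the periodic Kadomtsev–Petviashvili-II equation below $L^2$, arXiv:2407.12222.

[HSV] V. Hutson, W. Shen, G. Vickers, Estimates for the principal spectrum point for certain time-dependent parabolic operators, *Proc. Amer. Math. Soc.* 129 (2001).

[J] M. Johnson, The transverse instability of periodic waves in Zakharov–Kuznetsov type equations, arXiv:0905.4553.

[JZ] M. Johnson, K. Zumbrun, Transverse instability of periodic traveling waves in the generalized Kadomtsev–Petviashvili equation, arXiv:0909.1857.

[KM] S. Karlin, J. McGregor, Coincidence probabilities, *Pacific J. Math.* 9 (1959).

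[KP] T. Kappeler, J. Pöschel, *KdV & KAM*, Springer, 2003.

[Kr] I. Krichever, Spectral theory of two-dimensional periodic operators and its applications, *Russian Math. Surveys* 44 (1989).

[KS] R. Killip, B. Simon, Sum rules and spectral measures of Schrödinger operators with $L^2$ potentials, *Ann. of Math.* 170 (2009).

[Ma] V. Marchenko, *Sturm–Liouville Operators and Applications*, Birkhäuser, 1986.

[Mi] T. Mizumachi, Stability of line solitons for the KP-II equation in $\mathbb R^2$, *Mem. Amer. Math. Soc.* 238 (2015).

[MT] T. Mizumachi, N. Tzvetkov, Stability of the line soliton of the KP-II equation under periodic transverse perturbations, *Math. Ann.* 352 (2012).

[MW] W. Magnus, S. Winkler, *Hill's Equation*, Interscience, 1966.

[Sp] M. Spector, Stability of conoidal waves in media with positive and negative dispersion, *Sov. Phys. JETP* 67 (1988).
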